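\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ua}{\underline{a}}
\newcommand{\ut}{\underline{t}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{The Alon--F\"uredi theorem without a grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Alon--F\"uredi Theorem bounds from below the number of points of a finite grid at which a polynomial is nonzero. We show that the grid is not needed. Over any field, the same sharp bound holds on every finite set of simple zeros of an arbitrary polynomial system, once degrees are measured against the degree needed to separate one point from the rest. Nothing is assumed about the other zeros of the system or about its behavior at infinity. The bound also holds on every finite set which no curve meets in too many points. For instance, every function on $N$ isolated zeros of a system of quadrics is a polynomial of degree at most $\log_2 N$. The proof uses the method of multiplicities. We give applications to Cayley--Bacharach problems, to evaluation codes and to finite abelian groups. A variant of the argument gives a multiplicative lower bound for the covering gonality of every smooth complex complete intersection.
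\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Notation}
We write $\N=\{0,1,2,\dots\}$ and $\Z^+=\N\setminus\{0\}$. For $\alpha\in\N^n$ let $|\alpha|=\sum_i\alpha_i$, and let $\one=(1,\dots,1)$. The letter $F$ stands for any field, $\overline F$ for its algebraic closure, and $F[\ut]$ for $F[t_1,\dots,t_n]$.

Let $A\subset F^n$ be finite. For $f\in F[\ut]$ put $\UU_A(f)=\{x\in A\mid f(x)\ne0\}$. The \textbf{separation degree} of a point $x\in A$ is
\[ s_A(x)=\min\{\deg f \mid \UU_A(f)=\{x\}\}. \]
Thus $\max_x s_A(x)$ is the least $d$ such that every function on $A$ is a polynomial of degree at most $d$.

For $\ua=(a_1,\dots,a_n)\in(\Z^+)^n$ and an integer $N$ with $n\le N\le\sum_i a_i$, put
\[ \mm(\ua;N)=\min\Big\{\prod_i y_i \;\Big|\; y\in\Z^n,\ 1\le y_i\le a_i,\ \sum_i y_i=N\Big\}. \]
For $N<n$ put $\mm(\ua;N)=1$.

\subsection{The Alon--F\"uredi Theorem}
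Alon and F\"uredi proved two things about polynomials on a grid. In the notation above they read as follows.

\begin{thm}[Alon--F\"uredi \cite{AF}]\label{thm:AF}
Let $A=\prod_{i=1}^n A_i\subset F^n$ with $\#A_i=a_i$, and let $x\in A$.
\begin{enumerate}[$(a)$]
\item We have $s_A(x)=\sum_i(a_i-1)$.
\item If $f(x)\neq0$, then $\#\UU_A(f)\ge\mm(\ua;n+s_A(x)-\deg f)$.
\end{enumerate}
\end{thm}

Bishnoi, Clark, Potukuchi and Schmitt \cite{BCPS} refined part $(b)$. They also showed that it accounts for the Schwartz--Zippel Lemma, the minimum distance of Reed--Muller codes and the Jamison--Brouwer--Schrijver bound. Their proof is an induction on the factors of the grid.

Part $(b)$ makes sense for any finite set. It can fail: $s+1$ collinear points have separation degree $s$, whereas $\mm(2,\dots,2;n+s)=2^s$. One would like to know which property of a grid is responsible for it.

The main case studied so far is that of $n$ hypersurfaces of degrees $a_1,\dots,a_n$ with finite intersection in \emph{projective} space. Here $(a)$ is the Cayley--Bacharach Theorem, and $(b)$ is Conjecture CB12 of Eisenbud, Green and Harris \cite{EGH}. Partial results appear in \cite{GLS,CDS,CSS}. In characteristic zero CB12 follows from the Eisenbud--Green--Harris conjecture on Hilbert functions, which was recently proved there using division algebras and topological $K$-theory \cite{OAI}. That approach requires a regular sequence. A polynomial system with finitely many affine solutions need not supply one (Example \ref{ex:notCI}).

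Our main result removes this requirement. Call a finite set $A\subset F^n$ \textbf{$\ua$-bounded} if it satisfies at least one of the following conditions.
\begin{itemize}
\item \textbf{Condition (J).} For each $x\in A$ there are $g_1,\dots,g_n\in F[\ut]$ vanishing on $A$, with $\deg g_i\le a_i$, whose Jacobian determinant is nonzero at $x$.
\item \textbf{Condition (C).} We have $\ua=(a,\dots,a)$, and every irreducible curve $C\subset\overline F^{\,n}$ satisfies $\sum_{x\in A}\mult_x C\le a\deg C$.
\end{itemize}
Both conditions pass to subsets. Grids satisfy (J). Condition (C) holds for any set of isolated zeros in $\overline F^{\,n}$, simple or not, of any number of polynomials of degree at most $a$. Indeed, one of the polynomials is not identically zero on a given curve through a point of $A$, and B\'ezout's Theorem applies.

\begin{thm}[Gridless Alon--F\"uredi Theorem]\label{thm:main}
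Let $F$ be a field, let $A\subset F^n$ be $\ua$-bounded, and let $x\in A$. If $f\in F[\ut]$ and $f(x)\ne0$, then
\[ \#\UU_A(f)\ge\mm(\ua;n+s_A(x)-\deg f). \]
\end{thm}

The bound is sharp (\S\ref{sec:sharp}). We derive it from an inequality in which every point of $A$ takes part.

\begin{thm}\label{thm:sum}
Let $A\subset F^n$ be nonempty and $\ua$-bounded. Then $n+s_A(x)\le\sum_i a_i$ for all $x\in A$, and
\[ \sum_{x\in A}\frac1{\mm(\ua;n+s_A(x))}\ge1. \]
\end{thm}

Already the case $f=1$ of Theorem \ref{thm:main} has content.

\begin{cor}\label{cor:interp}
Let $a\geq 2$, and let $A\subset F^n$ consist of $N\ge1$ isolated zeros of a system of polynomials of degree at most $a$. Then every function on $A$ is a polynomial of degree at most $(a-1)\log_aN$.
\end{cor}

This should be compared with the trivial bound $N-1$ and with the bound $n(a-1)$, for which see \cite{CP}.

Theorems \ref{thm:main} and \ref{thm:sum} are proved in \S\ref{sec:proof}. The idea is to attach to each point of an \emph{arbitrary} finite set real numbers $y_1,\dots,y_n\ge1$ which behave like the side lengths of a grid. Their sum is $n+s_A(x)$, and at some point of $A$ their product is at most $\#A$. Conditions (J) and (C) serve only to show that $y_i\le a_i$.

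In \S\ref{sec:CB} we turn to Cayley--Bacharach problems and codes. We show that a set of subexponential size which fails to impose independent conditions in degree $d$ must have many points on some curve. We also bound the minimum distance and dual distance of evaluation codes.

In \S\ref{sec:groups} we apply Theorem \ref{thm:main} to binomial systems. This gives a sharp bound on the directed diameter of a finite abelian group with short relations, and a rectification theorem for subsets of $\Z/p\Z$.

In \S\ref{sec:curves} we run the same count along a curve. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite[\S4]{BDELU} asked for lower bounds on the measures of irrationality of complete intersections which are multiplicative in the degrees. Chen, Church and Zhao \cite{CCZ} obtained asymptotically sharp ones for \emph{general} complete intersections of sufficiently large degrees. Theorem \ref{thm:gon} gives one, with a smaller constant, for \emph{every} smooth complete intersection and all degrees.

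\subsection{Sources of the Method}
Several ideas below have precedents. The method of multiplicities is used as in \cite{DKSS}. Counting polynomials by their initial exponents is the idea behind Newton--Okounkov bodies; see \cite{KL} for their relation to adjoint linear systems and \cite{Tr} for several points. The supporting hyperplane at $\one$ is in the spirit of \cite{dFEM}. Differentiating to lower multiplicities is familiar from \cite{EKL}, and the Frobenius map replaces a vanishing theorem as in \cite{MS}. Estimates like Lemma \ref{lem:vol} are familiar in Diophantine geometry \cite{FW,Bo}. Nothing from \cite{OAI} is used.

\section{Preliminaries}

\subsection{Fractional Balls in Bins}
As in \cite{BCPS}, a vector $y$ in the definition of $\mm(\ua;N)$ may be viewed as a distribution of $N$ balls in bins of sizes $a_1,\dots,a_n$. We will need to know that nothing is gained by cutting the balls.

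\begin{lem}\label{lem:bins}
Let $N$ be an integer with $n\le N\le\sum_i a_i$.
\begin{enumerate}[$(a)$]
\item We have $\mm(\ua;N-1)\le\mm(\ua;N)$.
\item If $y\in\R^n$ satisfies $1\le y_i\le a_i$ and $\sum_i y_i=N$, then $\prod_i y_i\ge\mm(\ua;N)$.
\item If $\ua=(a,\dots,a)$ with $a\ge2$, then $\mm(\ua;N)\ge a^{(N-n)/(a-1)}$.
\end{enumerate}
\end{lem}
\begin{proof}
$(a)$ If $N>n$, remove a ball from a bin which holds at least two. If $N=n$, both sides are $1$.

$(b)$ The concave function $\sum_i\log y_i$ attains its minimum on this polytope at a vertex. At a vertex at least $n-1$ coordinates satisfy $y_i\in\{1,a_i\}$, so all coordinates are integers.

$(c)$ By concavity, $\log y\ge\frac{y-1}{a-1}\log a$ for $1\le y\le a$.
\end{proof}

\subsection{Dependencies}
A \textbf{dependency of degree $d$} on $A$ is a vector $c\in F^A$ such that $\sum_{z\in A}c_zf(z)=0$ for all $f$ of degree at most $d$.

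\begin{lem}\label{lem:dep}
For $d\in\N$, we have $s_A(x)>d$ if and only if there is a dependency $c$ of degree $d$ on $A$ with $c_x\ne0$.
\end{lem}
\begin{proof}
Both statements say that, on polynomials of degree at most $d$, evaluation at $x$ lies in the span of the evaluations at the other points of $A$.
\end{proof}

In particular, $s_A(x)$ is unchanged by extension of the field.

\subsection{Hasse Derivatives and Initial Exponents}
By \textbf{local coordinates} at $x\in F^n$ we mean linearly independent polynomials $u_1,\dots,u_n$ of degree one which vanish at $x$. For $\beta\in\N^n$, the Hasse derivative $D^\beta$ is the linear map given by
\[ D^\beta u^\alpha=\prod_i\binom{\alpha_i}{\beta_i}\,u^{\alpha-\beta}. \]
The \textbf{multiplicity} $m(g,z)$ of $g\neq 0$ at $z\in F^n$ is the least $|\beta|$ with $(D^\beta g)(z)\ne0$, and $m(0,z)=\infty$. It does not depend on the coordinates and is additive on products. Moreover \cite[Lemma 2.4]{DKSS},
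\begin{equation}\label{eq:mult}
m(D^\beta g,z)\ge m(g,z)-|\beta|.
\end{equation}
If $q$ is a power of a prime $p$, then Lucas's Theorem gives
\begin{align}
\binom{k}{q-1}&\equiv0\pmod p &&\text{unless } k\equiv-1\pmod q,\label{eq:L1}\\
\binom{k}{q}&\equiv1\pmod p &&\text{if } q\le k<2q.\label{eq:L2}
\end{align}

Order $\N^n$ first by $|\alpha|$ and then lexicographically. This order is compatible with addition. The \textbf{initial exponent} $\nu_x(g)$ of $g\ne0$ is the least $\alpha$ such that $u^\alpha$ occurs in $g$. We have
\[ |\nu_x(g)|=m(g,x),\qquad \nu_x(gg')=\nu_x(g)+\nu_x(g'). \]

\section{Proof of the Gridless Alon--F\"uredi Theorem}\label{sec:proof}

Until \S\ref{sec:finish}, $A$ is an arbitrary nonempty finite subset of $F^n$. A nonzero polynomial $g$ is \textbf{tight at} $x\in A$ if
\[ m(g,z)\ge m(g,x)\quad\text{for all } z\in A. \]
Every nonzero polynomial is tight at some point of $A$. A product of polynomials which are tight at $x$ is tight at $x$.

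In \S\ref{sec:enh} and \S\ref{sec:sides} we fix $x\in A$ and work in fixed local coordinates at $x$. We write $s=s_A(x)$ and $\nu=\nu_x$, and ``tight'' means tight at $x$. We fix a polynomial $h$ which vanishes on $A\setminus\{x\}$ and has $h(x)=1$. The \textbf{excess} of $g\ne0$ is
\[ \ex(g)=\deg g-m(g,x). \]
It is nonnegative and additive on products.

\subsection{A Multiplicity Enhancement of the Separation Degree}\label{sec:enh}

\begin{lem}\label{lem:diag}
Let $m\in\Z^+$. If $g$ is tight and $\nu(g)=m\one$, then $\ex(g)\ge ms$.
\end{lem}
\begin{proof}
We may assume $s\ge1$. By Lemma \ref{lem:dep} there is $c\in F^A$ with $c_x=1$ and
\begin{equation}\label{eq:dep}
\sum_{z\in A}c_z\,u(z)^\beta=0\qquad\text{whenever } |\beta|<s.
\end{equation}

\emph{Step 1: $F$ has characteristic $p>0$.} Let $q$ be a power of $p$, and write $q-1=jm+r$ with $0\le r<m$. Put
\[ G=g^j\,(u_1\cdots u_n)^r\,h^{nm},\qquad H=D^{(q-1)\one}G. \]
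Since $\nu(G)=(q-1)\one$, we have $H(x)\ne0$. For $z\in A\setminus\{x\}$, tightness gives
\[ m(G,z)\ge(j+1)nm>n(q-1), \]
so $H(z)=0$. Hence
\begin{equation}\label{eq:nonzero}
\sum_{z\in A}c_z^q\,H(z)\ne0.
\end{equation}
By \eqref{eq:L1}, $H$ is a linear combination of monomials of the form $u^{q\beta}$. The $q$-th power of \eqref{eq:dep} shows that those with $|\beta|<s$ contribute nothing to \eqref{eq:nonzero}. Therefore
\[ qs\le\deg H\le\deg G-n(q-1)= j\ex(g)+nm\deg h. \]
Now use $j\le q/m$, divide by $q$ and let $q\to\infty$.

\emph{Step 2: $F$ has characteristic $0$.} Let $R\subset F$ be the subring generated by the $u_i(z)$, the $c_z$, the coefficients of $g$ and $h$ as polynomials in $u$, and the inverse of the coefficient of $u^{m\one}$ in $g$. As $R$ is finitely generated, its quotient by a maximal ideal is a finite field. Reduction to this field preserves \eqref{eq:dep} and the equalities $c_x=h(x)=1$ and $\nu(g)=m\one$. For $z\ne x$ it preserves the conditions $h(z)=0$ and $m(g,z)\ge nm$. It does not increase degrees. Step 1 used only these facts, and did not need the points $z$ to be distinct. So it applies to the reductions and gives $\ex(g)\ge ms$.
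\end{proof}

Next we allow the initial exponent to be larger than $m\one$. In characteristic zero it would suffice to differentiate $g$. The following argument works in all characteristics.

\begin{lem}\label{lem:mono}
Let $m\in\Z^+$. If $g$ is tight and every coordinate of $\nu(g)$ is at least $m$, then $\ex(g)\ge ms$.
\end{lem}
\begin{proof}
Put
\[ \sigma=\inf\{\ex(g_0)/m_0 \mid g_0\text{ is tight},\ m_0\in\Z^+,\ \nu(g_0)=m_0\one\}. \]
The set is nonempty, as $g_0=u_1\cdots u_nh^n$ shows. By Lemma \ref{lem:diag} we have $\sigma\ge s$, so it is enough to prove $\ex(g)\ge m\sigma$.

Let $\varepsilon>0$, and choose $g_0$ and $m_0$ as above with $\ex(g_0)\le(\sigma+\varepsilon)m_0$. Let $M$ be the largest coordinate of $\nu(g)$. Let $q$ be a large power of the characteristic, or any large integer if the characteristic is zero. Put
\[ j=\Big\lfloor\frac q{2M}\Big\rfloor,\qquad j_0=\Big\lceil\frac{q-jm}{m_0}\Big\rceil,\qquad G=g^jg_0^{j_0}. \]
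Then $G$ is tight. Each coordinate of $\nu(G)$ is at least $q$ and at most $3q/2+m_0<2q$.

Let $\beta=\nu(G)-q\one$ and $G'=D^\beta G$. The binomial coefficients $\binom{q+\beta_i}{\beta_i}$ are nonzero in $F$; in positive characteristic this is \eqref{eq:L2}. So $u^{q\one}$ occurs in $G'$. Since the order is compatible with addition, $\nu(G')=q\one$. By \eqref{eq:mult}, $G'$ has multiplicity at least $nq$ at each point of $A$, so it is tight. Finally $\ex(G')\le\ex(G)$, because $\deg G'\le\deg G-|\beta|$. The definition of $\sigma$ now gives
\[ q\sigma\le\ex(G')\le j\ex(g)+(q-jm+m_0)(\sigma+\varepsilon). \]
Dividing by $q$ and letting $q\to\infty$, we get
\[ \sigma\le\frac{\ex(g)}{2M}+\Big(1-\frac m{2M}\Big)(\sigma+\varepsilon). \]
Letting $\varepsilon\to0$ yields $\ex(g)\ge m\sigma$.
\end{proof}

\subsection{Side Lengths}\label{sec:sides}

\begin{prop}\label{prop:sides}
There is $y\in\R^n$ with $y_i\ge1$ for all $i$ and $\sum_iy_i=n+s_A(x)$, such that
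\begin{equation}\label{eq:sides}
\deg g\ge y\cdot\nu_x(g)\qquad\text{for every $g$ which is tight at $x$.}
\end{equation}
\end{prop}
\begin{proof}
Write $y=\one+w$. We need a point $w$ of the compact set
\[ \Delta=\Big\{w\in\R_{\ge0}^n \;\Big|\; \sum_i w_i=s\Big\} \]
such that $w\cdot\nu(g)\le\ex(g)$ for all tight $g$. By compactness it suffices to treat finitely many tight polynomials $g_1,\dots,g_k$. We may assume that $u_1\cdots u_nh^n$ is among them.

Consider the problem of maximizing $\sum_iw_i$ subject to $w\ge0$ and $w\cdot\nu(g_l)\le\ex(g_l)$ for all $l$. It is feasible and bounded. By linear programming duality, its value is the minimum of $\sum_l\lambda_l\ex(g_l)$ over all $\lambda\ge0$ with $\sum_l\lambda_l\nu(g_l)\ge\one$ coordinatewise. This minimum is attained at a rational $\lambda$.

Choose $m\in\Z^+$ with $m\lambda$ integral. Lemma \ref{lem:mono}, applied to $\prod_lg_l^{m\lambda_l}$, shows that the minimum is at least $s$. Scaling down an optimal $w$ gives the required point of $\Delta$.
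\end{proof}

We call such a $y$ a vector of \textbf{side lengths} of $A$ at $x$. It depends on the local coordinates.

\subsection{Counting Initial Exponents}

\begin{prop}\label{prop:count}
For each $x\in A$, choose local coordinates at $x$ and a vector $y(x)$ of side lengths. Then
\[ \sum_{x\in A}\frac1{y_1(x)\cdots y_n(x)}\ge1. \]
\end{prop}
\begin{proof}
Let $k\in\Z^+$. For a polynomial $g$ of degree at most $k$, record the coefficient of $u^\alpha$ in its expansion at $x$, for every pair $(x,\alpha)\in A\times\N^n$ with $y(x)\cdot\alpha\le k$. This linear map is injective. Indeed, a nonzero $g$ is tight at some $x$, and by \eqref{eq:sides} the pair $(x,\nu_x(g))$ is among those recorded. Thus
\[ \binom{n+k}n\le\sum_{x\in A}\#\{\alpha\in\N^n\mid y(x)\cdot\alpha\le k\}. \]
As $k\to\infty$, the left side is asymptotic to $k^n/n!$, and the term indexed by $x$ is asymptotic to $k^n/(n!\prod_iy_i(x))$.
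\end{proof}

\subsection{Proof of the Bounds}\label{sec:finish}
Conditions (J) and (C) and the separation degrees are preserved on passing to $\overline F$. So we may assume that $F$ is algebraically closed.

\begin{lem}\label{lem:upper}
Let $A$ be $\ua$-bounded and let $x\in A$. There are local coordinates at $x$ in which every vector $y$ of side lengths satisfies $y_i\le a_i$ for all $i$.
\end{lem}
\begin{proof}
Under Condition (J), let $u_i$ be the linear part of $g_i$ at $x$. Then $g_i$ is tight at $x$, and $\nu_x(g_i)$ is the $i$-th unit vector. By \eqref{eq:sides}, $y_i\le\deg g_i\le a_i$.

Under Condition (C), take any local coordinates. Let $Z$ be the blow-up of $\PP^n$ at $A$, with hyperplane class $H$ and exceptional divisor $E=\sum_{z\in A}E_z$. The class $aH-E$ is nef. This is clear on curves inside $E$ or inside the hyperplane at infinity, and on all other curves it is Condition (C). Also $bH-E$ is ample for large $b$. The sum of a nef class and an ample class is ample \cite{Kl}, so $L=(a+\varepsilon)H-E$ is ample for every small rational $\varepsilon>0$.

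By Serre vanishing, $H^1(Z,mL-E)=0$ for all sufficiently large and divisible $m$. So the restriction $H^0(Z,mL)\to H^0(E,mL|_E)$ is onto. The sections of $mL$ are the polynomials of degree at most $(a+\varepsilon)m$ which have multiplicity at least $m$ at every point of $A$. Restriction to $E_x$ takes the part of degree $m$ of the expansion at $x$. Hence there is such a polynomial $g$ for which this part is $u_i^m$. It is tight at $x$, and \eqref{eq:sides} gives $my_i\le(a+\varepsilon)m$. Let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
By Proposition \ref{prop:sides} and Lemma \ref{lem:upper}, each $x\in A$ has side lengths with
\[ 1\le y_i(x)\le a_i,\qquad \sum_iy_i(x)=n+s_A(x). \]
This proves the first assertion. By Lemma \ref{lem:bins}$(b)$ we have $\prod_iy_i(x)\ge\mm(\ua;n+s_A(x))$. Apply Proposition \ref{prop:count}.
\end{proof}

\begin{cor}\label{cor:dep}
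Let $A$ be $\ua$-bounded, and let $c$ be a nonzero dependency of degree $d\in\N$ on $A$. Then $n+d+1\le\sum_ia_i$, and $c$ has at least $\mm(\ua;n+d+1)$ nonzero entries.
\end{cor}
\begin{proof}
The support $B$ of $c$ is $\ua$-bounded. By Lemma \ref{lem:dep}, $s_B(z)\ge d+1$ for all $z\in B$. Theorem \ref{thm:sum} gives the first assertion, and together with Lemma \ref{lem:bins}$(a)$ it gives $\#B/\mm(\ua;n+d+1)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $U=\UU_A(f)$ and $s=s_A(x)-\deg f$. If $s\le0$ the bound says only that $U$ is nonempty, so let $s\ge1$. If $\UU_U(g)=\{x\}$, then $\UU_A(fg)=\{x\}$. Hence $s_U(x)\ge s$. By Lemma \ref{lem:dep} there is a nonzero dependency of degree $s-1$ on $U$, and Corollary \ref{cor:dep} gives $\#U\ge\mm(\ua;n+s)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:interp}]
Condition (C) holds. Theorem \ref{thm:main} with $f=1$ and Lemma \ref{lem:bins}$(c)$ give $N\ge a^{s_A(x)/(a-1)}$ for all $x\in A$.
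\end{proof}

\subsection{Sharpness}\label{sec:sharp}
Let $A=\prod_iA_i$ be a grid with $\#A_i=a_i$. Equality holds in Theorem \ref{thm:sum}, since every term is $1/\#A$. If all the $a_i$ are equal, the bound of Corollary \ref{cor:interp} is attained.

For Theorem \ref{thm:main} we use the construction in \cite[\S3.3]{BCPS}. Given $0\le d\le\sum_i(a_i-1)$, let $y$ attain $\mm(\ua;\sum_ia_i-d)$. Choose $S_i\subset A_i$ of size $a_i-y_i$. Then $\prod_i\prod_{\lambda\in S_i}(t_i-\lambda)$ has degree $d$ and is nonzero at exactly $\prod_iy_i$ points of $A$.

\section{Connections with Cayley--Bacharach Problems and Coding Theory}\label{sec:CB}

\subsection{Dependent Sets and Curves}
A set which carries a nonzero dependency of degree $d$, and whose size is linear in $d$, tends to lie on a curve of low degree or on a small configuration of linear spaces. See \cite{Cou,LU} for precise statements. The next result has a weaker conclusion, but it applies to all sets of size less than $2^{d+1}$.

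\begin{cor}\label{cor:curve}
Let $A\subset F^n$ carry a nonzero dependency of degree $d$. Let $a\ge2$ be an integer with $\#A<a^{(d+1)/(a-1)}$. Then some irreducible curve $C\subset\overline F^{\,n}$ satisfies
\[ \sum_{x\in A}\mult_xC>a\deg C. \]
\end{cor}
\begin{proof}
Otherwise Condition (C) holds, contrary to Corollary \ref{cor:dep} and Lemma \ref{lem:bins}$(c)$.
\end{proof}

A grid $S^n$ with $\#S=a$ and $d+1=n(a-1)$ shows that the bound on $\#A$ cannot be relaxed.

\subsection{Evaluation Codes}
Let $C_d(A)\subset F^A$ be the linear code consisting of the restrictions to $A$ of the polynomials of degree at most $d$. Its dual consists of the dependencies of degree $d$. So Theorem \ref{thm:main} and Corollary \ref{cor:dep} give the following.

\begin{thm}\label{thm:codes}
Let $A$ be nonempty and $\ua$-bounded, and let $s=\min_xs_A(x)$.
\begin{enumerate}[$(a)$]
\item The minimum distance of $C_d(A)$ is at least $\mm(\ua;n+s-d)$.
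\item If $C_d(A)^\perp\ne0$, its minimum distance is at least $\mm(\ua;n+d+1)$.
\end{enumerate}
\end{thm}

Suppose for instance that $A\subset\PP^n$ is a reduced zero-dimensional complete intersection of degrees $a_1,\dots,a_n$. After extending the field, $A$ lies in an affine chart, where it satisfies Condition (J). The Cayley--Bacharach Theorem \cite{EGH} says that a form of degree $\sum_i a_i-n-1$ vanishing at all but one point of $A$ vanishes on $A$. So $s\ge\sum_i(a_i-1)$, and the bound in $(a)$ becomes $\mm(\ua;\sum_ia_i-d)$. This is the reduced case of CB12, or the minimum distance case of the conjecture in \cite[\S3]{CSS}. As noted above, in characteristic zero it also follows from \cite{OAI}.

\section{Applications to Finite Abelian Groups}\label{sec:groups}

Let $G$ be a finite abelian group generated by $\gamma_1,\dots,\gamma_n$. Define $\pi:\Z^n\to G$ by $\pi(\alpha)=\sum_j\alpha_j\gamma_j$. The \textbf{directed diameter} is the least $s$ such that every element of $G$ is $\pi(\alpha)$ for some $\alpha\in\N^n$ with $|\alpha|\le s$. A \textbf{relation of length at most $a$} is a vector $\alpha-\beta\in\ker\pi$ with $\alpha,\beta\in\N^n$ and $|\alpha|,|\beta|\le a$.

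Put
\[ A_G=\{(\chi(\gamma_1),\dots,\chi(\gamma_n))\mid\chi\text{ is a character of }G\}\subset\CC^n. \]
Then $\#A_G=\#G$, and $\ut^\alpha$ restricts to the function $\chi\mapsto\chi(\pi(\alpha))$. Distinct elements of $G$ give linearly independent functions. So the directed diameter is $\max_xs_{A_G}(x)$. Each relation $\alpha-\beta$ gives a binomial $\ut^\alpha-\ut^\beta$ which vanishes on $A_G$.

\subsection{Short Relations Force a Small Diameter}

\begin{thm}\label{thm:diam}
Suppose there are $n$ linearly independent relations, the $i$-th of length at most $a_i$. Then the directed diameter $s$ satisfies
\[ \mm(\ua;n+s)\le\#G. \]
In particular, if all $a_i=2$ then $s\le\log_2\#G$.
\end{thm}
\begin{proof}
Let the relations be $\alpha^{(i)}-\beta^{(i)}$. At $x\in A_G$, the Jacobian matrix of the corresponding binomials has $(i,j)$ entry
\[ x^{\alpha^{(i)}}\big(\alpha^{(i)}_j-\beta^{(i)}_j\big)x_j^{-1}. \]
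It is therefore invertible, and Condition (J) holds. Apply Theorem \ref{thm:main} with $f=1$.
\end{proof}

Equality holds for $\bigoplus_i\Z/y_i\Z$ with its standard generators, whenever $y$ attains the minimum $\mm(\ua;\sum_i y_i)$. The next example shows that the sets $A_G$ need not lie in a complete intersection of degrees $a_1,\dots,a_n$.

\begin{example}\label{ex:notCI}
Let $G=(\Z/3\Z)^6$, with basis $e_1,\dots,e_6$. Take as generators the twelve elements $\pm e_i$ together with
\[ \gamma_{13}=e_1+e_2+e_3,\qquad \gamma_{14}=e_4+e_5+e_6. \]
There are fourteen independent relations of length at most $2$:
\[ 2(\pm e_i)=\mp e_i,\qquad \gamma_{13}+(-e_1)=e_2+e_3,\qquad \gamma_{14}+(-e_4)=e_5+e_6. \]
So $A_G\subset\CC^{14}$ is $(2,\dots,2)$-bounded. Each of $2\gamma_{13}$, $\gamma_{13}+\gamma_{14}$ and $2\gamma_{14}$ is a sum of at most two generators in only one way. Hence no quadric vanishing on $A_G$ involves $t_{13}^2$, $t_{13}t_{14}$ or $t_{14}^2$. All such quadrics therefore contain a common line at infinity, and $A_G$ lies in no zero-dimensional projective intersection of quadrics.
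\end{example}

\subsection{Rectification}
A bijection between subsets of abelian groups is a \textbf{Freiman isomorphism of order $a$} if it and its inverse preserve all equalities between two sums of $a$ elements. Bilu, Lev and Ruzsa \cite{BLR} showed that subsets of $\Z/p\Z$ of at most a certain logarithmic size are Freiman isomorphic to sets of integers. Condition (C) gives a criterion in which the size of the set does not appear. We write $kS$ for the $k$-fold sumset of $S$.

\begin{thm}\label{thm:rect}
Let $p$ be prime and let $S\subset\Z/p\Z$. Let $a\ge2$ and $k\ge1$ be integers with $k+1>(a-1)\log_ap$. If $kS\ne\Z/p\Z$, then $S$ is Freiman isomorphic of order $a$ to a set of integers.
\end{thm}
\begin{proof}
We may assume $\#S\geq2$ and, after translating, $S=\{0,\gamma_1,\dots,\gamma_n\}$. Put $G=\Z/p\Z$. Its directed diameter is at least $k+1$. Let $\Lambda\subset\Z^n$ be generated by the relations of length at most $a$. Let $\Lambda'$ consist of the vectors of $\Z^n$ which have a positive multiple in $\Lambda$. We claim that $\pi(\Lambda')=0$.

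Suppose that $v\in\Lambda'$ and $\pi(v)\ne0$. Then the Laurent monomial $\ut^v$ takes distinct values at the $p$ points of $A_G$. Let $C$ be an irreducible curve meeting $A_G$. If some binomial of degree at most $a$ coming from a relation is not identically zero on $C$, then B\'ezout's Theorem gives
\[ \sum_{x\in A_G}\mult_xC\le a\deg C. \]
Otherwise a power of $\ut^v$ equals $1$ on $C$, so $\ut^v$ is constant on $C$. Then $C$ contains only one point $x$ of $A_G$, and $\mult_xC\le\deg C$. Thus Condition (C) holds. Theorem \ref{thm:main} and Lemma \ref{lem:bins}$(c)$ now give $p\ge a^{(k+1)/(a-1)}$, a contradiction. This proves the claim.

Map $S$ to the free abelian group $\Z^n/\Lambda'$ by sending $0$ to $0$ and $\gamma_j$ to the class of the $j$-th unit vector. By the definition of $\Lambda$, this preserves equalities between sums of $a$ elements. By the claim, the inverse map is induced by the homomorphism $\pi$. So we have a Freiman isomorphism of order $a$ onto a finite subset of a free abelian group. Compose it with a homomorphism to $\Z$ which is injective on the $a$-fold sumset of that subset.
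\end{proof}

\section{Applications to Covering Families of Curves}\label{sec:curves}

In this section we work over $\CC$. For a curve, the role of the side lengths is played by the slopes of the normal bundle, and the count of Proposition \ref{prop:count} leads to the same problem about balls in bins.

The \textbf{covering degree} of a projective variety $X$ is the least degree of an irreducible curve in $X$ through a very general point. The \textbf{covering gonality} is the least gonality of the normalization of such a curve.

\begin{thm}\label{thm:gon}
Let $X\subset\PP^n$ be a smooth complete intersection of dimension $k\ge1$ and degrees $d_1\ge\dots\ge d_r\ge2$, where $r=n-k\ge1$. Put $\underline d=(d_1,\dots,d_r)$ and $D=\sum_id_i$. Then
\[ \operatorname{cov.deg}(X)\ge\mm(\underline d;D-k+1),\qquad \operatorname{cov.gon}(X)\ge\Big(\frac n{n+1}\Big)^{n}\mm(\underline d;D-k). \]
In particular, if $d_r>k$ then $\operatorname{cov.gon}(X)>\mathrm e^{-1}\,d_1\cdots d_{r-1}(d_r-k)$.
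\end{thm}

The last assertion uses the fact that $\mm$ is attained by the greedy distribution, which puts one ball in each bin and then fills the largest bins first \cite[Lemma 2.1]{BCPS}. Linear sections show that both invariants are at most $d_1\cdots d_r$.

\subsection{Counting Along a Curve}
Let $C$ be a smooth connected projective curve, and let $Z$ be a smooth projective variety of dimension $l+1$. Let $\varphi:C\to Z$ be birational onto its image. The \textbf{normal bundle} $\NN$ is the quotient of $\varphi^*T_Z$ by the saturation of $T_C$. Let $\mu_1\ge\dots\ge\mu_l$ be the slopes of its Harder--Narasimhan quotients, each repeated according to rank.

\begin{lem}\label{lem:vol}
If $\mu_l>0$ and $L$ is an ample line bundle on $Z$, then
\[ (\deg\varphi^*L)^{l+1}\ge(L^{l+1})\,\mu_1\cdots\mu_l. \]
\end{lem}
\begin{proof}
Put $\lambda=\deg\varphi^*L$. Filter $H^0(Z,L^{\otimes j})$ by multiplicity at a general point of $\varphi(C)$. A section of multiplicity at least $m$ there has multiplicity at least $m$ at every point of $\varphi(C)$. So its Taylor term of degree $m$ defines a section of $\Sym^m\varphi^*\Omega_Z\otimes\varphi^*L^{\otimes j}$. This section lies generically, hence everywhere, in the subbundle
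\[ \mathcal V_m=\Sym^m\NN^\vee\otimes\varphi^*L^{\otimes j}. \]
Thus the $m$-th quotient of the filtration embeds in $H^0(C,\mathcal V_m)$.

Tensor products and symmetric powers of semistable bundles are semistable \cite[\S6.4]{Laz}. So $\mathcal V_m$ has a filtration with semistable quotients whose slopes, repeated according to rank, are $j\lambda-\mu\cdot\alpha$ for $\alpha\in\N^l$ with $|\alpha|=m$. A semistable bundle of rank $\rho$ and slope $\tau$ has no nonzero sections if $\tau<0$. If $\tau\geq0$ it has $h^0\le\rho(\tau+1)$, as one sees by twisting down by $\lfloor\tau\rfloor+1$ points. Hence, as $j\to\infty$,
\[ h^0(Z,L^{\otimes j})\le\sum_{\mu\cdot\alpha\le j\lambda}(j\lambda-\mu\cdot\alpha+1)\sim\frac{(j\lambda)^{l+1}}{(l+1)!\,\mu_1\cdots\mu_l}. \]
The left side is asymptotic to $(L^{l+1})\,j^{l+1}/(l+1)!$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gon}}
Let $\iota:C\to X$ be the normalization of an irreducible curve of degree $\delta$ through a very general point. Let $\psi:C\to\PP^1$ have degree $\gamma\geq1$. We treat two cases together:
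\begin{enumerate}[(i)]
\item $Z=\PP^n$, $\varphi=\iota$ and $l=n-1$;
\item $Z=\PP^n\times\PP^1$, $\varphi=(\iota,\psi)$ and $l=n$.
\end{enumerate}
Put $y_i=\mu_i/\delta$.

\emph{Step 1: $y_i\ge1$ for all $i$.} The map $\iota^*T_{\PP^n}\to\NN$ is generically onto, and $T_{\PP^n}(-1)$ is globally generated. So every nonzero quotient bundle of $\NN$ has slope at least $\delta$.

\emph{Step 2: for $0\le j\le l$ we have}
\begin{equation}\label{eq:tails}
\sum_{j<i\le l}y_i\ge\sum_{j<i\le r}d_i.
\end{equation}
Since $X$ is smooth, the differentials of its equations give an exact sequence
\[ 0\to\KK\to\NN\to\bigoplus_{i=1}^r\iota^*\OO(d_i)\to0. \]
We first show that every quotient sheaf of $\KK$ has nonnegative degree.

Let $\KK_0$ be the normal bundle of $C$ in $X$. The normalizations of curves in $X$ form countably many smooth families over smooth bases. A very general point of $X$ lies outside the images of the nondominant families and outside the critical values of the dominant ones. So $C$ belongs to a family whose map to $X$ is a submersion at some point of $C$. Hence $\KK_0$ is generically generated by global sections, and its quotients have nonnegative degree. In case (i), $\KK=\KK_0$. In case (ii), $\KK$ is an extension of $\KK_0$ by a line bundle which contains $\psi^*T_{\PP^1}$ and so has positive degree. The assertion about $\KK$ follows.

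Now let $\NN_j$ be a term of rank $j$ in the Harder--Narasimhan filtration of $\NN$, possibly $0$ or $\NN$. The bundle $\NN/\NN_j$ has degree $\delta\sum_{i>j}y_i$. It is an extension of a quotient $\mathcal Q$ of $\bigoplus_i\iota^*\OO(d_i)$, of some rank $\rho\ge r-j$, by a quotient of $\KK$. The direct sum of some $\rho$ of the summands embeds in $\mathcal Q$, so $\deg\mathcal Q\ge\delta\sum_{j<i\le r}d_i$. This proves \eqref{eq:tails} for such $j$. Between consecutive such values the left side of \eqref{eq:tails} is linear in $j$ and the right side is convex. So \eqref{eq:tails} holds for all $j$.

\emph{Step 3: $\prod_iy_i\ge\mm(\underline d;D-l+r)$.} If $D<l$, this follows from Step 1. Otherwise let $z$ be the greedy distribution of $D$ balls in $l$ bins of sizes $d_1,\dots,d_r,1,\dots,1$. By Steps 1 and 2,
\[ \sum_{i>j}z_i=\max\Big(l-j,\sum_{j<i\le r}d_i\Big)\le\sum_{i>j}y_i\qquad(0\le j\le l). \]
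The numbers $1/y_i$ are positive and nondecreasing, so summation by parts gives
\[ \sum_i\log\frac{z_i}{y_i}\le\sum_i\frac{z_i-y_i}{y_i}\le0. \]
The first $r$ bins hold $D-l+r$ balls. Hence $\prod_iy_i\ge\prod_iz_i\ge\mm(\underline d;D-l+r)$.

\emph{Step 4.} In case (i), Lemma \ref{lem:vol} with $L=\OO(1)$ gives $\delta^n\ge\delta^{n-1}\prod_iy_i$. So $\delta\ge\mm(\underline d;D-k+1)$.

In case (ii), take $L=\OO(n\gamma,\delta)$. Then $\deg\varphi^*L=(n+1)\gamma\delta$ and $(L^{n+1})=(n+1)(n\gamma)^n\delta$. Lemma \ref{lem:vol} gives
\[ \gamma\ge\Big(\frac n{n+1}\Big)^n\prod_iy_i\ge\Big(\frac n{n+1}\Big)^n\mm(\underline d;D-k). \]
This completes the proof. \qed

\section{Open Problems}

For unequal degrees, Theorem \ref{thm:main} requires simple zeros. We do not know whether it holds for arbitrary isolated zeros of $n$ polynomials of degrees $a_1,\dots,a_n$. Nor do we know whether the factor $(n/(n+1))^n$ can be removed from Theorem \ref{thm:gon}.

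Our method controls the separation degrees of a set but not its whole Hilbert function, so it does not recover the main theorem of \cite{OAI}. We end with the natural common generalization for sets of points. If $A$ is $\ua$-bounded, is there a down-set $B\subset\prod_i\{0,\dots,a_i-1\}$ such that
\[ \dim C_d(A)=\#\{\alpha\in B \mid |\alpha|\le d\}\qquad\text{for all } d\,? \]

\end{document}
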